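\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\shl}{\mathscr{L}}
\newcommand{\shg}{\mathscr{G}}
\newcommand{\oX}{\overline{X}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title{Spacelike immersions and Hopf's conjecture}
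\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension $2m$ whose universal cover has a spacelike immersion into $\R^{2m,r}$, equivariant under a representation in $\mathrm{O}(2m,r)$. We prove that $(-1)^m\chi(M)>0$ as soon as $\pi_1(M)$ is hyperbolic or relatively hyperbolic. The proof shows that there is a non-zero $L^2$ harmonic form of middle degree with values in the flat bundle of spinors.

This settles Hopf's conjecture, with strict sign and in all even dimensions, for the $p$-manifolds attached to convex cocompact groups in the pseudo-hyperbolic spaces $\HH^{p,q}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Hopf's conjecture predicts that a closed negatively curved manifold $M$ of dimension $2m$ satisfies
\begin{equation}\label{eq:hopf}
(-1)^m\chi(M)>0.
\end{equation}
For $m\leq2$ this follows from the Gauss--Bonnet formula (see~\cite{Ch55}). In higher dimension the model is the K\"ahler case, treated by Gromov~\cite{Gr91}, and we begin with its two steps. First, the K\"ahler form has a bounded primitive on the universal cover, and the Lefschetz theorem then confines the $L^2$ harmonic forms to the middle degree. This gives the weak inequality. Second, one shows that such forms exist, by twisting with a line bundle of small curvature. This makes the inequality strict.

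The manifolds studied here need not carry any complex structure. Denote by $\R^{n,r}$ the space $\R^{n+r}$ endowed with a quadratic form having $n$ positive and $r$ negative squares. We say that a closed connected manifold $M$ of dimension $n$ is \emph{spacelike} if, for some $r$, there are a representation and an equivariant immersion
\begin{equation}\label{eq:data}
\rho\colon\pi_1(M)\to\mathrm{O}(n,r),\qquad F\colon\widetilde M\to\R^{n,r},
\end{equation}
such that the metric induced by $F$ is positive definite.

The main source of such manifolds is pseudo-hyperbolic geometry. Convex cocompact groups in $\HH^{p,q}$ were introduced by Danciger, Gu\'eritaud and Kassel~\cite{DGK18}. When the boundary of the group is a $(p-1)$-sphere, Seppi, Smith and Toulisse~\cite{SST23} attach to it a spacelike $p$-manifold, and Beyrer and Kassel~\cite{BK23} show that the corresponding representations fill entire components of the character variety. Examples which are not lattices are given in~\cite{LM19,MST23}. For a convex spacelike hypersurface of $\HH^{p,1}$, the sign of $\chi$ may be read off the Gauss equation. In higher codimension this argument is not available and, to our knowledge, \eqref{eq:hopf} was not known.

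The closest earlier work concerns the neighbouring class of convex projective manifolds. Tamburelli~\cite{Ta26} proves $\chi\geq0$ for them in dimension four, by showing that the cohomology of a suitable flat bundle is concentrated in degree two. His vanishing range does not decide the sign in higher dimension. The non-vanishing of $\chi$ for that class is raised as a question by Bucher, Francaviglia and Rago~\cite[Question~1.3]{BFR26}.

Our main result (Theorem~\ref{th:main}) is the following.
\begin{quote}
\emph{A spacelike manifold of dimension $2m$ satisfies~\eqref{eq:hopf} whenever its fundamental group is hyperbolic, or hyperbolic relative to proper subgroups.}
\end{quote}
There is no condition on $m$, on the codimension, on the curvature or on the peripheral subgroups.

Let us describe the proof. Set $X=\widetilde M$ and let $S$ be a module over the Clifford algebra of $\R^{n,r}$. On the $S$-valued forms on $X$, Clifford multiplication by $dF$ behaves as a Lefschetz operator, and $F$ is a bounded primitive of it. The first step of~\cite{Gr91} can therefore be carried out. Once $F$ is normalized, one gets for the Laplacian in degree $k$
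\begin{equation}\label{eq:gapintro}
\Delta\geq(n/2-k)^2.
\end{equation}
For hyperbolic manifolds this is a vanishing theorem of Matsushima--Murakami type~\cite{MM63}.

The second step has to be replaced, and this is the heart of the paper. The section of $X$ by a hyperplane of signature $(n-1,r)$, which we call a \emph{wall}, is again spacelike of maximal dimension. Its dimension is odd, so by~\eqref{eq:gapintro} it has no $L^2$ cohomology at all. Suppose that the same holds for $X$. By cutting along walls, we show that the sheaf of $L^2$ forms on the Bowditch compactification of $X$ is exact at every conical point. Its cohomology at infinity then lives on a finite non-empty invariant set, and there is no such set.

The difficulty is that the metric on $S$ attached to a wall is in general not comparable with the one attached to $X$. The discrepancy grows exponentially, at a rate which may exceed the spectral gap. We remove this obstacle by a non-equivariant deformation of $F$, which preserves the $L^2$ spaces and the bound~\eqref{eq:gapintro} and lowers the rate.

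\section{Reminders on $L^2$ forms and on boundaries}

Manifolds are of class $C^\infty$. The letter $C$ stands for a positive constant which may change from one line to the next. Two positive functions, or two metrics, are \emph{comparable} if each is bounded by $C$ times the other.

\subsubsection*{$L^2$ forms}
Let $(X,g)$ be a complete Riemannian manifold, $S$ a finite-dimensional complex vector space and $h$ a smooth Hermitian metric on the trivial bundle $X\times S$. We do not assume $h$ constant. Forms take their values in $S$, and $d$ is the usual differential, in the sense of distributions. Denote by $d^*$ its formal adjoint and set
\[
Q=d+d^*,\qquad \Delta=Q^2.
\]
The operator $Q$ is essentially self-adjoint on the smooth forms with compact support (see~\cite{Ch73}). Its domain consists of the $\alpha\in L^2$ such that $d\alpha$ and $d^*\alpha$ are in $L^2$, and $\|Q\alpha\|^2=\|d\alpha\|^2+\|d^*\alpha\|^2$. We write $\Harm^k$ for the kernel of $Q$ in degree $k$. We say that $(X,g,h)$ is \emph{$L^2$-acyclic} if every closed $L^2$ form is the differential of an $L^2$ form. In that case $\Harm^k=0$ for all $k$.

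The next lemma is a form of the Combes--Thomas argument~\cite{CT73}.

\begin{lemma}\label{le:weight}
Assume that $\|Q\alpha\|\geq c\|\alpha\|$ on the domain of $Q$, with $c>0$. Let $\psi$ be a real function with Lipschitz constant less than $c$. If $d\alpha=0$ and $e^\psi\alpha\in L^2$, then $\alpha=d\beta$ with $e^\psi\beta\in L^2$. In particular, $(X,g,h)$ is $L^2$-acyclic.
\end{lemma}

\begin{proof}
The operator $d_\psi=e^\psi de^{-\psi}=d-d\psi\wedge$ is a bounded perturbation of $d$, and its image is contained in its kernel. The difference $d_\psi+d_\psi^*-Q$ has norm $\|d\psi\|_\infty<c$. Hence $d_\psi+d_\psi^*$ is invertible and we may write $e^\psi\alpha=d_\psi\omega+d_\psi^*\omega$. The form $d_\psi^*\omega$ belongs to $\ker d_\psi$ and is orthogonal to this space, so it vanishes. Take $\beta=e^{-\psi}\omega$.
\end{proof}

We also need the Poincar\'e lemma on a cylinder (cf.~\cite{Ch80}).

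\begin{lemma}\label{le:cyl}
Let $(\Sigma,g,h)$ be $L^2$-acyclic and let $I$ be a bounded open interval. Endow $\Sigma\times I$ with the metric $g+dt^2$ and the pull-back of $h$. Then every closed $L^2$ form on $\Sigma\times I$ has an $L^2$ primitive.
\end{lemma}

\begin{proof}
Write the form as $\beta=\beta_0(t)+dt\wedge\beta_1(t)$. Then $d_\Sigma\beta_0=0$ and $\partial_t\beta_0=d_\Sigma\beta_1$. The forms
\[
\bar\beta=\frac1{|I|}\int_I\beta_0(s)\,ds,\qquad
\kappa(t)=\frac1{|I|}\int_I\int_s^t\beta_1(\tau)\,d\tau\,ds
\]
are in $L^2$, and $\beta=\bar\beta+d\kappa$. Since $\bar\beta$ is a closed form on $\Sigma$, it has an $L^2$ primitive.
\end{proof}

\subsubsection*{The Bowditch boundary}
By a \emph{relatively hyperbolic group} we mean a finitely generated group, not virtually cyclic, which is hyperbolic relative to a finite family of proper subgroups. The family may be empty, so that non-elementary hyperbolic groups are included.

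Let $\Gamma$ be such a group, with a finite generating set. For $0<\lambda<1$, the Floyd metric is the path metric on the Cayley graph for which an edge at distance $j$ from the unit has length $\lambda^j$. We use the following results of Bowditch~\cite{Bo12} and Gerasimov~\cite{Ge12}. There is a compact metrizable space $\Gamma\sqcup Z$, in which $\Gamma$ is open, dense and discrete, to which the left translations extend, and such that:
\begin{enumerate}[{\rm(a)}]
\item every injective sequence in $\Gamma$ has a subsequence which converges to a constant map with value in $Z$, locally uniformly outside one point of $Z$;
\item $Z$ is infinite and every orbit in $Z$ is dense in $Z$;
\item all but countably many $a\in Z$ are \emph{conical}: there are $\gamma_k\in\Gamma$ and $a_+\neq a_-$ in $Z$ with $\gamma_ka\to a_+$ and $\gamma_kz\to a_-$ for all $z\in Z\setminus\{a\}$;
\item for some $\lambda$, the identity of $\Gamma$ extends to a continuous map from the Floyd completion onto $\Gamma\sqcup Z$.
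\end{enumerate}

Assume that $\Gamma$ acts freely, properly, cocompactly and isometrically on a connected Riemannian manifold $(X,g)$, and fix $o\in X$. By (d), two sequences of $\Gamma$ at bounded distance have the same limits in $Z$. The orbit map thus yields a compact Hausdorff $\Gamma$-space $\oX=X\sqcup Z$, in which $x_k\to z\in Z$ if and only if $\gamma_k\to z$ whenever $\dist(x_k,\gamma_ko)$ is bounded. By (a), the sequence in (c) may be chosen so that
\begin{equation}\label{eq:conical}
\gamma_ka\to a_+,\qquad \gamma_k\to a_-\ \text{ locally uniformly on }\oX\setminus\{a\}.
\end{equation}

A path $x(t)$ of speed at most $c$ is called a $c$-quasi-geodesic if $|t-t'|\leq c\dist(x(t),x(t'))+c$ for all $t,t'$.

\begin{lemma}\label{le:vis}
Let $A$ and $B$ be disjoint closed subsets of $\oX$.
\begin{enumerate}[{\rm(i)}]
\item For each $c$, there is a compact subset of $X$ which meets every $c$-quasi-geodesic from $A\cap X$ to $B\cap X$.
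\item Let $g'$ be a metric comparable with $g$, with distance $\dist'$. Then
\[
\dist'(x,y)\geq\dist'(x,o)-C\quad\text{for }x\in A\cap X,\ y\in B\cap X.
\]
\item The distance between $A\cap X$ and $B\cap X$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is Karlsson's argument~\cite{Ka03}. Consider a quasi-geodesic of the Cayley graph whose closest point to the unit is at distance $j$, and parametrize it from that point. At time $t$ its distance to the unit is at least $\max(j,|t|/C-C-j)$. Its Floyd length is therefore at most $C(1+j)\lambda^j$. By (d), if a sequence of $c$-quasi-geodesics of $X$ leaves every compact set, their two endpoints have a common accumulation point in $Z$.

(ii) Apply (i) to a minimizing geodesic of $g'$.

(iii) If $\dist(x_k,y_k)\to0$ with $x_k\in A$ and $y_k\in B$, then $x_k$ is bounded by (ii), and a limit point belongs to $A\cap B$.
\end{proof}

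\section{Spinors along a spacelike immersion}

Let $E=\R^{n,r}$ with $n\geq1$, and denote its bilinear form by $\la\cdot,\cdot\ra$.

\begin{definition}
Let $X$ be a manifold of dimension $n$. An immersion $F\colon X\to E$ is \emph{spacelike} if $g=\la dF,dF\ra$ is positive definite. It is \emph{complete} if $g$ is complete, and \emph{normalized} if $\la F,F\ra=-1$.
\end{definition}

\begin{notation}
\begin{enumerate}[{\rm(i)}]
\item We identify $T_xX$ with its image $T_x\subset E$, a maximal positive subspace. Its orthogonal $N_x$ is negative definite. If $F$ is normalized, then $F(x)\in N_x$.
\item For $v\in E$ we write $v=v^T+v^N$ and $|v|_x^2=\la v^T,v^T\ra-\la v^N,v^N\ra$.
\item We denote by $(e_i)$ a local orthonormal frame of $X$ and by $\II_{ij}=\II_{ji}\in N_x$ the components of the second fundamental form.
\item We denote by $\eps_i$ the exterior product by the covector dual to $e_i$ and by $\iota_i$ the interior product by $e_i$.
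\end{enumerate}
\end{notation}

Let $S\neq0$ be a finite-dimensional complex module over the Clifford algebra of $E$, with the convention $vw+wv=-2\la v,w\ra$. Let $G$ be the identity component of the spin group. It acts on $S$, and on $E$ by conjugation.

A Hermitian product on $S$ is \emph{adapted} to a maximal positive subspace $T$ if the vectors of $T$ are skew-adjoint and those of $T^\perp$ are self-adjoint. One obtains such a product by averaging over the finite group generated by orthonormal bases of $T$ and $T^\perp$. The group $G$ is transitive on the contractible space of maximal positive subspaces. Hence the stabilizer of $T$ is connected. It preserves any adapted product, since its Lie algebra $\bigwedge^2T\oplus\bigwedge^2T^\perp$ acts by skew-adjoint operators. We may thus choose
\begin{equation}\label{eq:family}
\text{a $G$-equivariant family $(h_T)_T$, with $h_T$ adapted to $T$.}
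\end{equation}
A spacelike immersion defines the metric $h_x=h_{T_x}$ on $X\times S$.

\begin{lemma}\label{le:conn}
The trivial connection on $X\times S$ is $\nabla+\phi$, where $\nabla$ is unitary and
\[
\phi_i:=\phi(e_i)=\frac12\sum_je_j\II_{ij}
\]
is self-adjoint. Clifford multiplication by tangent vectors is parallel for $\nabla$ and the Levi-Civita connection.
\end{lemma}

\begin{proof}
Write locally $T_x=\sigma(x)T_0$ with $\sigma(x)\in G$. Decompose $\sigma^{-1}d\sigma=\omega_0+\omega_1$, where $\omega_0$ takes its values in the Lie algebra of the stabilizer of $T_0$ and $\omega_1$ in the span of $T_0\cdot T_0^\perp$. In the trivialization given by $\sigma$, the metric $h$ is constant and the trivial connection is $d+\omega_0+\omega_1$. Let $\nabla$ correspond to $d+\omega_0$ and $\phi$ to $\omega_1$.

The same decomposition holds on $X\times E$. There $\nabla$ preserves $T$ and $N$, whereas $[\phi,\cdot\,]$ exchanges them. Hence $\nabla$ induces the Levi-Civita connection on $T$, and $[\phi_i,e_k]=\II_{ik}$. The formula for $\phi_i$ follows, since $[e_j\nu,e_k]=2\delta_{jk}\nu$ for $\nu\in N$.
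\end{proof}

We let $v\in E$ act on forms by $v(\alpha\otimes s)=(-1)^{\deg\alpha}\alpha\otimes vs$, so that $v$ anticommutes with $\eps_i$ and $\iota_i$. Then
\[
d=\sum_i\eps_i(\nabla_i+\phi_i),\qquad d^*=\sum_i\iota_i(-\nabla_i+\phi_i).
\]
We introduce the operators
\[
L=\sum_i\eps_ie_i,\qquad \Lambda=\sum_i\iota_ie_i,\qquad R=[\Lambda,d],
\]
of degrees $1$, $-1$ and $0$. The brackets are ordinary commutators. On forms of degree $0$, the operator $-R$ is the Dirac operator along a spacelike submanifold used by Witten~\cite{Wi81}.

\begin{proposition}\label{pro:ident}
\begin{enumerate}[{\rm(i)}]
\item The operator $R$ is formally self-adjoint and $\Delta=R^2$.
\item If $F$ is normalized, then $RF+FR=n-2k$ on forms of degree $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $\Lambda$ is parallel, and the anticommutation rules give
\begin{equation}\label{eq:comm}
[\Lambda,\eps_i]=-e_i,\quad[\Lambda,e_i]=-2\iota_i,\quad[\Lambda,\iota_i]=0,\quad[\Lambda,\nu]=0\ \ (\nu\in N).
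\end{equation}

(i) By~\eqref{eq:comm} and the symmetry of $\II$,
\begin{align*}
R&=-\sum_ie_i\nabla_i-\frac12\sum_{i,j}(e_ie_j+2\eps_i\iota_j)\II_{ij}\\
&=-\sum_ie_i\nabla_i+\frac12\sum_i\II_{ii}-\sum_{i,j}\eps_i\iota_j\II_{ij}.
\end{align*}
Each of the last three sums is formally self-adjoint. Using~\eqref{eq:comm} once more,
\[
[\Lambda,R]=2\sum_i\iota_i\nabla_i+\sum_{i,j}e_i\iota_j\II_{ij}
=2\sum_i\iota_i(\nabla_i-\phi_i)=-2d^*.
\]
Apply the derivation $[\Lambda,\cdot\,]$ to $d^2=0$. We get $Rd+dR=0$. Applying it again, we get $2R^2-2(d^*d+dd^*)=0$.

(ii) The derivative of $F$ along $e_i$ is $e_i$, so that $d\circ F+F\circ d=L$. Since $F$ is a normal vector, it commutes with $\Lambda$. Therefore
\[
RF+FR=[\Lambda,L]=\sum_i(-e_i^2-2\eps_i\iota_i)=n-2k.\qedhere
\]
\end{proof}

\begin{corollary}\label{co:gap}
Let $F$ be complete and normalized.
\begin{enumerate}[{\rm(i)}]
\item If $\alpha$ has degree $k$ and lies in the domain of $Q$, then $\|Q\alpha\|\geq|n/2-k|\,\|\alpha\|$.
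\item If $n$ is odd, then $(X,g,h)$ is $L^2$-acyclic.
\item If $n=2m$, then $\Harm^k=0$ for $k\neq m$. If moreover $\Harm^m=0$, then $\|Q\alpha\|\geq\|\alpha\|$ on the whole domain of $Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We may assume $\alpha$ smooth with compact support. The operator $F$ is self-adjoint and $F^2=1$. Hence
\[
|n-2k|\,\|\alpha\|^2=2\,|\mathrm{Re}\,(R\alpha,F\alpha)|\leq2\,\|R\alpha\|\,\|\alpha\|=2\,\|Q\alpha\|\,\|\alpha\|.
\]

(ii) follows from (i) and Lemma~\ref{le:weight}.

(iii) The first assertion follows from (i), which also gives $\Delta\geq1$ on the forms whose degree has the parity of $m+1$. Since $Q$ exchanges even and odd forms, the restrictions of $\Delta$ to these two spaces have the same non-zero spectrum. Thus the spectrum of $\Delta$ lies in $\{0\}\cup[1,\infty)$, and it contains $0$ only if $0$ is an eigenvalue.
\end{proof}

\section{Walls}

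In this section and the next two, $X$ is connected, $F\colon X\to E$ is a normalized spacelike immersion, and we assume
\begin{equation}\label{hyp:main}
\left\{\parbox{62ex}{
$n=2m$, a relatively hyperbolic group $\Gamma$ acts freely, properly and cocompactly on $X$, and $F$ is equivariant under a representation $\rho\colon\Gamma\to\mathrm{O}(E)$.}\right.
\end{equation}
In particular, $F$ is complete and $\II$ is bounded. We keep the notations $o$, $Z$ and $\oX$ of Section~2.

The orthogonal projection $X\to T_o$ does not decrease the length of tangent vectors. By completeness it is a covering, hence a diffeomorphism. Thus $F$ is an embedding, and its image is the graph of a map $T_o\to N_o$ whose differential has norm less than $1$. (This well-known argument does not involve the nature of $\Gamma$.) We identify $X$ with its image and $\Gamma$ with $\rho(\Gamma)$. We have
\begin{equation}\label{eq:achr}
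X\simeq\R^n,\qquad \la x-y,x-y\ra>0\ \text{ for $x\neq y$ in $X$}.
\end{equation}

\begin{notation}
For $p\in E$ and $x\in X$ we set $\ell_p(x)=-\la x,p\ra$. We write $\ell$ instead of $\ell_o$.
\end{notation}

By~\eqref{eq:achr}, $\ell_y(x)\geq1$ for $x,y\in X$, with equality only for $x=y$. Since $x$ is a unit vector of $N_x$, we have for all $p\in E$
\begin{equation}\label{eq:grad}
|d\ell_p|^2=|p^T|_x^2=\la p,p\ra+|p^N|_x^2\geq\la p,p\ra+\ell_p^2.
\end{equation}

\begin{lemma}\label{le:ell}
There are constants $K$ and $c$ such that, for all $x,y\in X$:
\begin{enumerate}[{\rm(i)}]
\item $|y|_x\leq K\ell_y(x)$, and hence $\log\ell_y$ is $K$-Lipschitz;
\item there is a $c$-quasi-geodesic from $x$ to $y$, of length at most $\log(2\ell_y(x))$, along which $\ell_y$ decreases.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\ell_{y_k}(x_k)/|y_k|_{x_k}\to0$. Then $|y_k|_{x_k}\to\infty$. Using the action of $\Gamma$ and extracting, we may assume that $x_k\to x$ in $X$ and that $y_k/|y_k|_{x_k}$ tends to a non-zero isotropic vector $\xi$. The function $\ell_\xi$ is non-negative on $X$ and vanishes at $x$. Its differential at $x$ is zero, that is, $\xi\in N_x$. But $N_x$ is negative definite.

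(ii) Set $\varrho=\operatorname{arcosh}\ell_y$, so that $0\leq\varrho-\log\ell_y\leq\log2$. By~\eqref{eq:grad}, $|d\varrho|\geq1$ outside $y$. Follow the line of steepest descent of $\varrho$ from $x$, at unit speed. By completeness it reaches $y$, after a time at most $\varrho(x)$. Along this line,
\[
|t-t'|\leq|\varrho(x(t))-\varrho(x(t'))|\leq K\dist(x(t),x(t'))+\log2.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:mult}
Let $A$ and $B$ be disjoint closed subsets of $\oX$. There is $c_0>0$ such that
\[
\ell_y(x)\geq c_0\,\ell(x)\,\ell(y)\quad\text{for }x\in A\cap X,\ y\in B\cap X.
\]
\end{lemma}

\begin{proof}
Cover $\oX$ by two closed sets $A'$ and $B'$ with $A'\cap A=B'\cap B=\emptyset$. Let $z\in A'\cap X$. By Lemmas~\ref{le:ell}~(ii) and~\ref{le:vis}~(i), a fixed compact set contains a point at which $\ell_x\leq\ell_x(z)$. By Lemma~\ref{le:ell}~(i), we deduce $\ell(x)=\ell_x(o)\leq C_1\ell_x(z)$, where $C_1$ depends neither on $x$ nor on $z$. In the same way, $\ell(y)\leq C_1\ell_y(z)$ for $z\in B'\cap X$.

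Consequently the vector $p=x/\ell(x)+y/\ell(y)$ satisfies $\ell_p\geq1/C_1$ on the whole of $X$. Since $\ell_p$ is bounded below and $X$ is complete, $\inf|d\ell_p|=0$. Then~\eqref{eq:grad} gives
\[
\frac1{C_1^2}\leq-\la p,p\ra=\frac1{\ell(x)^2}+\frac1{\ell(y)^2}+\frac{2\,\ell_y(x)}{\ell(x)\ell(y)}.
\]
This proves the result when $\ell(x)$ and $\ell(y)$ are both at least $2C_1$. If for instance $\ell(x)\leq2C_1$, then $\dist(x,o)$ is bounded and $\ell_y(x)$ is comparable with $\ell_y(o)=\ell(y)$, by Lemma~\ref{le:ell}.
\end{proof}

\begin{definition}
Let $y\neq z$ be points of $X$ and let $v$ be the positive multiple of $z-y$ such that $\la v,v\ra=1$. The function $f=\la\cdot,v\ra$ on $X$, a positive multiple of $\ell_y-\ell_z$, is called a \emph{wall function}. The set $\Sigma=f^{-1}(0)$ is called a \emph{wall}.
\end{definition}

\begin{proposition}\label{pro:sep}
Let $a\in Z$ be conical and let $A\subset\oX\setminus\{a\}$ be closed in $\oX$. There are open neighbourhoods $U_-$ of $A$ and $U_+$ of $a$ in $\oX$, and a wall function $f$, such that $\pm f>0$ on $U_\pm\cap X$.
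\end{proposition}

\begin{proof}
Choose $U_-\supset A$ open, with $a$ outside its closure. Let $\gamma_k$ and $a_\pm$ be as in~\eqref{eq:conical}. Let $V_\pm$ be open neighbourhoods of $a_\pm$ with disjoint closures, and let $c_0$ be the constant given by Lemma~\ref{le:mult} for these closures. Set $z_k=\gamma_k^{-1}o$. By~\eqref{eq:conical}, $z_k\to a$.

Fix $j$ such that $\gamma_jU_-\subset V_-$ and $\gamma_ja\in V_+$. For $k$ large enough,
\[
\gamma_jz_k\in V_+,\qquad\gamma_kz_j\in V_-,\qquad\gamma_ka\in V_+,\qquad c_0\,\ell_{z_j}(z_k)>1.
\]
Set $U_+=\gamma_k^{-1}V_+$. For $x\in U_-\cap X$, Lemma~\ref{le:mult} applied to $\gamma_jx$ and $\gamma_jz_k$ gives
\[
\ell_{z_k}(x)\geq c_0\,\ell_{z_j}(x)\,\ell_{z_j}(z_k)>\ell_{z_j}(x).
\]
For $x\in U_+\cap X$, the same lemma applied to $\gamma_kx$ and $\gamma_kz_j$ gives $\ell_{z_j}(x)>\ell_{z_k}(x)$. Take $y=z_j$ and $z=z_k$.
\end{proof}

Let $f=\la\cdot,v\ra$ be a wall function. We have $|\grad f|^2=1+|v^N|_x^2\geq1$. Hence the flow of the unit vector field $\mathbf{n}=\grad f/|\grad f|$ defines a diffeomorphism $\Sigma\times\R\simeq X$. We denote by $t$ the second coordinate. It has the same sign as $f$.

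\begin{proposition}\label{pro:collar}
Let $0<\delta\leq1$ and set $W=\{|t|<\delta\}$. Let $\beta$ be a closed form on $W$ such that $\ell^{1/2}\beta\in L^2(W)$. Then $\beta=d\eta$ on $W$, with $\ell^{-1/2}\eta\in L^2(W)$. Moreover, $|dt|$ is bounded on $W$.
\end{proposition}

\begin{proof}
(a) The Hessian of $f$ is $\la\II,v^N\ra$, which is bounded by $C|\grad f|$. Hence $\nabla\mathbf{n}$ is bounded, and the flow of $\mathbf{n}$ is uniformly bi-Lipschitz for times in $[-1,1]$. It follows that $g$ is comparable on $W$ with $g|_\Sigma+dt^2$. Since $\phi$ and $d\log\ell$ are bounded, the values of $h$ and $\ell$ at $(x,t)\in W$ are comparable with their values at $(x,0)$.

(b) The hyperplane $E'=v^\perp$ has signature $(n-1,r)$. The inclusion of $\Sigma$ in $E'$ is spacelike and normalized, and it is complete since $\Sigma$ is closed in $X$. The space $S$ is a Clifford module for $E'$, and $T'\mapsto h_{T'\oplus\R v}$ is a family as in~\eqref{eq:family}. Denote by $h^\Sigma$ the resulting metric on $\Sigma\times S$. Since $n-1$ is odd, $(\Sigma,g|_\Sigma,h^\Sigma)$ is $L^2$-acyclic by Corollary~\ref{co:gap}~(ii).

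(c) Let us compare $h^\Sigma_x$ and $h_x$ at $x\in\Sigma$. Write $v=(\cosh\theta)\,\mathbf{n}+(\sinh\theta)\,\nu$, where $\theta\geq0$ and $\nu$ is a unit vector of $N_x$. The element $\exp(\frac\theta2\,\mathbf{n}\nu)$ of $G$ fixes $T_x\Sigma$ and sends $\mathbf{n}$ to $v$. Hence it carries $h_x$ to $h^\Sigma_x$. The operator $\mathbf{n}\nu$ is self-adjoint for $h_x$ and has square $1$. Therefore $e^{-\theta}h_x\leq h^\Sigma_x\leq e^\theta h_x$. As $v$ is a linear combination of two fixed points of $X$, Lemma~\ref{le:ell}~(i) gives $e^\theta\leq2|v|_x\leq C\ell(x)$. We obtain
\begin{equation}\label{eq:loss}
C^{-1}\ell^{-1}h\leq h^\Sigma\leq C\ell\,h\quad\text{on }\Sigma.
\end{equation}

(d) By (a) and the upper bound in~\eqref{eq:loss}, the form $\beta$ is square integrable for $g|_\Sigma+dt^2$ and $h^\Sigma$. By (b) and Lemma~\ref{le:cyl}, it has a primitive $\eta$ with the same property. The lower bound in~\eqref{eq:loss} shows that $\ell^{-1/2}\eta\in L^2(W)$.
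\end{proof}

\section{Primitives with weights and supports}

We keep~\eqref{hyp:main} and examine the consequences of the additional hypothesis
\begin{equation}\label{hyp:zero}
\Harm^m=0.
\end{equation}
By Corollary~\ref{co:gap}~(iii) and Lemma~\ref{le:weight}, it implies that $(X,g,h)$ is $L^2$-acyclic.

\subsubsection*{Weights}
Proposition~\ref{pro:collar} involves the weights $\ell^{\pm1/2}$. Lemma~\ref{le:weight} would handle them if we had $K<2$, but there is no reason for this to hold. We therefore replace $F$ with the map
\[
F'(x)=\frac1{\sqrt2}\Bigl(x+\bigl(\sqrt{\ell(x)^2+1}-\ell(x)\bigr)\,o\Bigr).
\]

\begin{lemma}\label{le:deform}
The map $F'$ is a complete normalized spacelike immersion. The metrics $g'$ and $h'$ which it defines are comparable with $g$ and $h$, and the distance of $g'$ satisfies
\begin{equation}\label{eq:rate}
\dist'(x,o)\geq\frac1{\sqrt2}\log\ell(x)-1.
\end{equation}
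\end{lemma}

\begin{proof}
(a) Write $x=w+\ell\,o$ with $w\in o^\perp$. Then $\la w,w\ra=\ell^2-1$ and $\sqrt2\,F'=w+\sqrt{\ell^2+1}\,o$. Hence $\la F',F'\ra=-1$. Setting $u=\operatorname{arsinh}\ell$, we get
\[
2g'=\la dw,dw\ra-\frac{\ell^2}{\ell^2+1}\,d\ell^2=g+du^2.
\]
Since $|du|_g\leq K$, the metric $g'$ is positive definite, comparable with $g$, and complete. The same formula gives $|du|_{g'}\leq\sqrt2$. This implies~\eqref{eq:rate}, because $u\geq\log\ell$ and $u(o)<1$.

(b) The tangent space $T'_x$ of $F'$ consists of the vectors
\[
Y'=Y+\Bigl(\frac{\ell}{\sqrt{\ell^2+1}}-1\Bigr)d\ell(Y)\,o,\qquad Y\in T_x.
\]
The coefficient in parentheses has absolute value at most $\ell^{-2}$. By Lemma~\ref{le:ell}~(i), $|o|_x\leq K\ell$ and $|d\ell(Y)|\leq K\ell\,|Y|_x$. Together with (a), this gives
\[
|Y'|_x^2\leq(1+K^2)^2\,|Y|_x^2\leq(1+K^2)^2\,\la Y',Y'\ra.
\]
The maximal positive subspaces on which $|\cdot|_o^2\leq(1+K^2)^2\la\cdot,\cdot\ra$ form a compact set. An element of $G$ which sends $T_x$ to $T_o$ sends $T'_x$ into this set. By the equivariance in~\eqref{eq:family}, $h'$ and $h$ are comparable.
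\end{proof}

\begin{proposition}\label{pro:weights}
Assume~\eqref{hyp:zero}. Let $\psi$ be $\frac34$-Lipschitz for $g'$. If $d\alpha=0$ and $e^\psi\alpha\in L^2$, then $\alpha=d\beta$ with $e^\psi\beta\in L^2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:deform}, $F$ and $F'$ define the same $L^2$ forms, and the differential is the same for both. Hence $(X,g',h')$ is $L^2$-acyclic and has no non-zero $L^2$ harmonic form. Corollary~\ref{co:gap}~(iii), which requires no group action, shows that its operator $Q'$ satisfies $\|Q'\alpha\|'\geq\|\alpha\|'$. We conclude by Lemma~\ref{le:weight}, applied to $(X,g',h')$ with $c=1$.
\end{proof}

\subsubsection*{Supports}

\begin{proposition}\label{pro:support}
Assume~\eqref{hyp:zero}. Let $A\subset\oX$ be closed and let $a\in Z\setminus A$ be conical. Let $\alpha$ be a closed $L^2$ form on $X$ which vanishes outside $A$. Then $\alpha$ has an $L^2$ primitive which vanishes on $U\cap X$ for some neighbourhood $U$ of $a$.
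\end{proposition}

\begin{proof}
(a) Let $f$ and $U_\pm$ be given by Proposition~\ref{pro:sep}, and let $B\subset U_+$ be a closed neighbourhood of $a$. The closure of the wall $\Sigma$ in $\oX$ does not meet $A\cup B$. By Lemma~\ref{le:vis}~(iii), there is $\delta\in(0,1]$ such that
\[
t\leq-\delta\ \text{ on }A\cap X,\qquad t\geq\delta\ \text{ on }B\cap X.
\]
Set $W=\{|t|<\delta\}$ and
\[
\psi(x)=\tfrac34\dist'\bigl(x,(A\cup B)\cap X\bigr).
\]
By Lemma~\ref{le:vis}~(ii), $\psi(x)\geq\frac34\dist'(x,o)-C$ on $\Sigma$, and hence on $W$. Since $3/(4\sqrt2)>1/2$, we deduce from~\eqref{eq:rate} that
\begin{equation}\label{eq:psi}
\ell^{1/2}\leq Ce^\psi\quad\text{on }W.
\end{equation}

(b) We have $e^\psi\alpha=\alpha$. By Proposition~\ref{pro:weights}, $\alpha=d\beta$ with $e^\psi\beta\in L^2$. In particular $\beta\in L^2$. The form $\beta$ is closed on $\{t>-\delta\}$, and $\ell^{1/2}\beta\in L^2(W)$ by~\eqref{eq:psi}. By Proposition~\ref{pro:collar} and~\eqref{eq:psi} again, $\beta=d\eta$ on $W$ with $e^{-\psi}\eta\in L^2(W)$.

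(c) Let $\zeta$ be a smooth function of $t$, equal to $0$ for $t\leq-\delta/2$ and to $1$ for $t\geq\delta/2$. Consider the form on $X$
\[
\beta'=\zeta\beta+d\zeta\wedge\eta.
\]
It equals $0$ on $\{t<-\delta/2\}$, $d(\zeta\eta)$ on $W$, and $\beta$ on $\{t>\delta/2\}$. Hence it is closed. Moreover $e^{-\psi}\beta'\in L^2$. Applying Proposition~\ref{pro:weights} with $-\psi$, we find $\omega$ such that $\beta'=d\omega$ and $e^{-\psi}\omega\in L^2$.

(d) Set $\zeta_1(x)=\max\bigl(0,1-\dist(x,B\cap X)\bigr)$. The function $\psi$ is bounded on the support of $\zeta_1$. Therefore $d(\zeta_1\omega)=\zeta_1\beta'+d\zeta_1\wedge\omega$ is in $L^2$. On the interior of $B\cap X$ this form equals $\beta'=\beta$. Thus $\beta-d(\zeta_1\omega)$ is the required primitive.
\end{proof}

\section{$L^2$ cohomology at infinity}

As in Zucker's work on locally symmetric spaces~\cite{Zu82}, we localize the $L^2$ complex on a compactification. For soft sheaves and their cohomology, see~\cite[Chap.~II]{KS90}. Sections of a sheaf $\shg$ over a subset $A$ are denoted by $\shg(A)$.

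\begin{definition}
For $U$ open in $\oX$, let $\shl^k(U)$ be the space of $k$-forms $\alpha$ on $U\cap X$ such that every point of $U$ has a neighbourhood $U'\subset U$ with $\alpha,d\alpha\in L^2(U'\cap X)$.
\end{definition}

This defines a bounded complex of sheaves $\shl^\bullet$ on $\oX$. Since $\oX$ is compact, its global sections are the $L^2$ forms with $L^2$ differential. Its restriction to $X$ is a resolution of the constant sheaf with stalk $S$.

\begin{lemma}\label{le:soft}
\begin{enumerate}[{\rm(i)}]
\item The sheaves $\shl^k$ are soft.
\item A sheaf $\shg$ of vector spaces on $Z$ whose stalks vanish outside a countable set is soft.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, a section over a closed set $A$ extends to an open neighbourhood $U$ of $A$.

(i) Choose disjoint closed neighbourhoods of $A$ and of $\oX\setminus U$. By Lemma~\ref{le:vis}~(iii), there is a bounded Lipschitz function on $X$ which equals $1$ on the first and $0$ on the second. Multiply the section by this function and extend it by zero.

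(ii) Fix a metric on $Z$. Choose $s>0$ such that the closed $s$-neighbourhood of $A$ lies in $U$ and no point of the countable set is at distance exactly $s$ from $A$. The section vanishes near every point at distance $s$ from $A$. Its restriction to the $s$-neighbourhood may thus be extended by zero.
\end{proof}

\begin{lemma}\label{le:stalk}
Assume~\eqref{hyp:zero}. If $a\in Z$ is conical, the complex of stalks $\shl^\bullet_a$ is exact.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:soft}~(i), a closed germ at $a$ is represented by a global section $\alpha$ such that $d\alpha$ vanishes near $a$. By Proposition~\ref{pro:support}, $d\alpha=d\beta$, where $\beta\in L^2$ vanishes near $a$. The form $\alpha-\beta$ is closed and represents the same germ. It has an $L^2$ primitive, since $X$ is $L^2$-acyclic.
\end{proof}

\begin{theorem}\label{th:nonvan}
Under hypothesis~\eqref{hyp:main}, one has $\Harm^m\neq0$.
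\end{theorem}

\begin{proof}
Assume~\eqref{hyp:zero}.

(a) By Lemma~\ref{le:soft}~(i), the restriction $\shl^\bullet(\oX)\to\shl^\bullet(Z)$ is surjective. Its kernel is the complex of sections with compact support in $X$, which computes $H^*_c(X;S)$. The complex $\shl^\bullet(\oX)$ is exact and $X\simeq\R^n$. Therefore
\[
H^{n-1}\bigl(\shl^\bullet(Z)\bigr)\simeq H^n_c(X;S)\simeq S.
\]

(b) Let $\shg^k$ be the $k$-th cohomology sheaf of $\shl^\bullet|_Z$. By Lemma~\ref{le:stalk}, its stalks vanish outside a countable set, so it is soft by Lemma~\ref{le:soft}~(ii). The terms of $\shl^\bullet|_Z$ are soft as well. Hence the hypercohomology spectral sequence degenerates, and
\[
\shg^{n-1}(Z)\simeq H^{n-1}\bigl(\shl^\bullet(Z)\bigr)\simeq S.
\]

(c) Let $P\subset Z$ be the set of points at which the stalk of $\shg^{n-1}$ is not zero. It is non-empty, since $S\neq0$. By softness, $\shg^{n-1}(Z)$ maps onto the direct sum of any finite family of stalks. Hence $P$ has at most $\dim S$ elements.

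The elements of $\Gamma$ which lie in the identity component of $\mathrm{O}(E)$ form a subgroup of finite index. Each of them lifts to $G$, and such a lift acts on $X\times S$ preserving $g$, $h$ and $d$. Thus $P$ is invariant under this subgroup, and $\Gamma$ has a finite orbit in $Z$. This contradicts property (b) of the Bowditch boundary.
\end{proof}

\section{Applications: Euler characteristics}

\begin{theorem}\label{th:main}
Let $M$ be a closed connected manifold of dimension $n=2m\geq2$. Assume that there are a representation $\rho\colon\pi_1(M)\to\mathrm{O}(n,r)$ and a $\rho$-equivariant spacelike immersion $\widetilde M\to\R^{n,r}$. If $\pi_1(M)$ is hyperbolic, or hyperbolic relative to a finite family of proper subgroups, then
\[
(-1)^m\chi(M)>0.
\]
\end{theorem}

\begin{proof}
Set $X=\widetilde M$ and $\Gamma=\pi_1(M)$, and denote the immersion by $F_0$.

(a) The function $\varphi=\la F_0,F_0\ra$ descends to $M$. For a large constant $c$, set
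\[
F=c^{-1}\bigl(F_0,\sqrt{c^2+\varphi}\,\bigr)\colon X\to E:=\R^{n,r}\oplus\R^{0,1}.
\]
This map is equivariant for the trivial action on $\R^{0,1}$, and $\la F,F\ra=-1$. Since $M$ is compact, the form
\[
c^2\la dF,dF\ra=\la dF_0,dF_0\ra-\frac{d\varphi^2}{4(c^2+\varphi)}
\]
is positive definite for $c$ large. We saw in Section~4 that $F$ is then an embedding and that $X\simeq\R^n$. Hence $\rho$ is faithful, and $\Gamma$ has cohomological dimension $n\geq2$, so it is not virtually cyclic. Thus~\eqref{hyp:main} holds.

(b) The inverse image of $\Gamma$ in $G$ is a finitely generated linear group. By Selberg's lemma it has a torsion-free subgroup $\Gamma_0$ of finite index. This group maps isomorphically onto a subgroup of finite index of $\Gamma$. On the finite cover $M_0=\Gamma_0\backslash X$, the module $S$ defines a flat bundle with a Hermitian metric, and $Q$ descends to an elliptic operator. Its index, from even to odd forms, is $\chi(M_0)\dim S$.

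By Atiyah's $L^2$ index theorem~\cite{At76}, this index is the alternating sum of the von Neumann dimensions $\dim_{\Gamma_0}\Harm^k$. In view of Corollary~\ref{co:gap}~(iii),
\begin{equation}\label{eq:index}
(-1)^m\,[\Gamma:\Gamma_0]\,\chi(M)\,\dim S=\dim_{\Gamma_0}\Harm^m.
\end{equation}
The von Neumann dimension of a non-zero Hilbert module is positive, and $\Harm^m\neq0$ by Theorem~\ref{th:nonvan}.
\end{proof}

\begin{corollary}
Hopf's conjecture~\eqref{eq:hopf} holds for every spacelike manifold of even dimension which admits a metric of negative sectional curvature.
\end{corollary}

\begin{proof}
The fundamental group of such a manifold is hyperbolic.
\end{proof}

The space $\HH^{p,q}$ is the quotient by $\pm1$ of the quadric $\{\la x,x\ra=-1\}$ in $\R^{p,q+1}$. Every pseudo-Riemannian manifold of signature $(p,q)$ and constant curvature $-1$ is locally modelled on this quadric, with structure group $\mathrm{O}(p,q+1)$.

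\begin{corollary}\label{co:sub}
Let $p=2m\geq2$ and $q\geq0$. Let $M$ be a closed connected $p$-manifold with a spacelike immersion into a manifold of signature $(p,q)$ and constant curvature $-1$. If $\pi_1(M)$ is relatively hyperbolic, then $(-1)^m\chi(M)>0$. In particular, no finite cover of $M$ fibres over the circle.
\end{corollary}

\begin{proof}
The developing map and the holonomy of the ambient manifold provide the data~\eqref{eq:data}, with $r=q+1$.
\end{proof}

\begin{corollary}
Let $p=2m\geq2$ and $q\geq1$. Let $\Gamma$ be a torsion-free hyperbolic group whose boundary is homeomorphic to the sphere of dimension $p-1$. If $\Gamma$ has an $\HH^{p,q}$-convex cocompact representation in $\mathrm{PO}(p,q+1)$, then $(-1)^m\chi(\Gamma)>0$.
\end{corollary}

\begin{proof}
By~\cite{SST23}, such a representation preserves a complete maximal spacelike submanifold of $\HH^{p,q}$, diffeomorphic to $\R^p$, on which $\Gamma$ acts freely, properly and cocompactly. Lift this submanifold to a submanifold $X$ of the quadric. By~\eqref{eq:achr}, $X\cap(-X)=\emptyset$. Hence each element of $\Gamma$ has a unique lift to $\mathrm{O}(p,q+1)$ which preserves $X$. Apply Theorem~\ref{th:main} to $\Gamma\backslash X$.
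\end{proof}

\subsubsection*{Final remarks}
Some hypothesis on the group is necessary in Theorem~\ref{th:main}. A product of spacelike manifolds is spacelike, and the product of two closed hyperbolic manifolds of odd dimension has zero Euler characteristic. Without any such hypothesis, formula~\eqref{eq:index} remains valid and gives the weak inequality. We do not know how to describe all spacelike manifolds with $\chi=0$.

It is also essential that the number of positive squares be equal to the dimension of $M$, since every manifold immerses in some Euclidean space. This is where the method stops: it gives no information on a negatively curved manifold for which no data~\eqref{eq:data} exist.

\end{document}
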